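\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bq}{\bar q}
\newcommand{\bmu}{\bar\mu}
\newcommand{\He}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sd}{sd}
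\allowdisplaybreaks[2]
\title[Fluctuations of the SK ground state]{The fluctuation exponent of the Sherrington--Kirkpatrick ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the ground-state energy of the Sherrington--Kirkpatrick model at zero external field has variance $N^{1/3+o(1)}$, which confirms the predicted fluctuation exponent $1/6$. The same estimate holds for the free energy, uniformly over all inverse temperatures in $[\beta_0,\infty]$ with $\beta_0>1$. We also obtain two-sided upper-tail bounds with exponent $6/5$, centered at the mean, for deviations as small as $N^{1/6+\varepsilon}$. The main tool is an exact concavity property of the finite-volume free energy as a function of the covariance of the disorder.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The ground-state energy of the Sherrington--Kirkpatrick (SK) model \cite{SK} is the maximum of a Gaussian quadratic form over the hypercube. Its leading order is given by Parisi's formula \cite{Parisi}, proved at positive temperature by Guerra and Talagrand \cite{Guerra,Talagrand} and at zero temperature by Auffinger and Chen \cite{AC}. This paper determines the exponent of its fluctuations.

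Building on Kondor's replica calculation \cite{Kondor}, Crisanti, Paladin, Sommers, and Vulpiani predicted fluctuations of order $N^{1/6}$ in the spin glass phase \cite{CPSV}. Parisi and Rizzo carried the calculation down to zero temperature \cite{PR}. For the ground state, a competing exponent $1/4$ was proposed on heuristic and numerical grounds \cite{BKM,Palassini}.

Rigorous progress began with superconcentration, proved by Chatterjee at positive temperature \cite{Chatterjee} and by Chen, Handschy, and Lerman for the ground state \cite{CHL}. Aronow and Lopatto \cite{AL} then showed that the variance lies between orders $N^{4/15}$ and $N^{7/15}$ at every subcritical temperature, including zero. Their proof uses Lopatto's theorem that the Parisi measure has interval support \cite{Lopatto}. For each fixed finite $\beta>1$, two preprints of OpenAI establish the exponent $1/6$ \cite{OAIscale}, the convergence of the variance divided by $N^{1/3}$, and the existence of a limit law \cite{OAIlaw}. Results at fixed $\beta$ do not transfer to the ground state, since the two energies differ by a random quantity of order $N$. To our knowledge, the exponents in \cite{AL} were the best available at zero temperature.

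The method of \cite{AL} compares exponential moments of the energy with their thermodynamic limits. It therefore cannot resolve deviations below the error in the mean, which is bounded there by $O(N^{1/3})$. We instead compare the finite system with small perturbations of itself, so that this error cancels.

\subsection{Main results}
Let $(g_{ij})_{i<j}$ be independent standard Gaussian variables. For $\sigma\in\{-1,1\}^N$, put
\[
 H_N(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad
 X_{N,\beta}=\frac1\beta\log\sum_\sigma e^{\beta H_N(\sigma)},\qquad
 X_{N,\infty}=G_N=\max_\sigma H_N(\sigma).
\]

\begin{theorem}\label{thm:variance}
Fix $\beta_0>1$ and $0<\varepsilon<1/6$. There exists $N_0$ such that, for every $N\ge N_0$ and $\beta\in[\beta_0,\infty]$,
\[
 N^{1/3-\varepsilon}\le\Var X_{N,\beta}\le N^{1/3+\varepsilon},
\]
and $N^{1/6-\varepsilon}\le|X_{N,\beta}-\E X_{N,\beta}|\le N^{1/6+\varepsilon}$ with probability at least $1-N^{-\varepsilon/3}$. In particular,
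\[
 \Var G_N=N^{1/3+o(1)}.
\]
\end{theorem}

This follows from an estimate for centered exponential moments, which is sharp up to constants.

\begin{theorem}\label{thm:moments}
Fix $\beta_0>1$. There exist $c,C>0$, depending only on $\beta_0$, with the following property. For every $\varepsilon>0$, all $N\ge N_0(\beta_0,\varepsilon)$, and all $\beta\in[\beta_0,\infty]$,
\begin{equation}\label{eq:moments}
 cN\lambda^6\le\log\E e^{\lambda(X_{N,\beta}-\E X_{N,\beta})}\le CN\lambda^6,
 \qquad N^{-1/6+\varepsilon}\le\lambda\le c,
\end{equation}
and
\begin{equation}\label{eq:tails}
 e^{-Cx^{6/5}}\le\Prob\{X_{N,\beta}-\E X_{N,\beta}\ge xN^{1/6}\}\le e^{-cx^{6/5}},
 \qquad N^{\varepsilon}\le x\le cN^{5/6}.
\end{equation}
\end{theorem}

The tail bounds in \cite{AL} are centered at the thermodynamic value and begin at deviations of order $N^{1/3}$. The bounds \eqref{eq:tails} connect that regime to the scale of typical fluctuations. We do not remove the factor $N^{o(1)}$ in Theorem~\ref{thm:variance}, and we do not obtain a limit law. At fixed finite $\beta$, the variance asymptotics in \cite{OAIlaw} are therefore more precise. Our proof does not use \cite{OAIscale,OAIlaw}.

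\subsection{Ideas of the proof}
We use the enriched model of Guerra and Mourrat \cite{Guerra,MourratHJ}, in which the couplings and a Gaussian field are integrated out by nested exponential moments. The exponent of a moment is called its level. Let $\Psi(s,c)$ be the change in the free energy per spin when the couplings and a field of variance $c$ are placed at level $s$, minus $c/2$. We prove that $|\Psi(s,c)|\le C\lambda^5$ for $s\le\lambda$ and $c\le\lambda^3$, as long as $\lambda\ge N^{-1/6+\varepsilon}$.

\medskip
\emph{Step 1: Concavity.}
A key observation of \cite{AL} is that the disorder is uniformly log-concave after conditioning on one spin configuration. We condition on two. A gauge transformation exchanges them, and this shows that the enriched free energy is concave in all of its variances at every finite $N$. For a single spin, this concavity is due to Chen, Issa, and Mourrat \cite{CIM}; see also \cite{BM}.

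\medskip
\emph{Step 2: Regularization.}
We run the optimized interpolation of \cite{AL} only for time $N^{-1/2}$. Concavity locates the optimizing profile well enough to show that this changes the total free energy by $O(N^{1/6}\log^2N)$. In the resulting system, one spin interacts with the others through a single scalar field, up to an error of order $N^{-1/4}$. This replaces the smoothness that is missing at zero temperature.

\medskip
\emph{Step 3: An equation of state.}
At levels of order $\lambda$, the mean overlap $q$ is of order $\lambda$. We show that it satisfies a cubic equation with error $o(\lambda^3)$. This is a finite-volume version of the expansion of Parisi's self-consistency equation near zero. The cubic term comes from a Hermite expansion in one row of the coupling matrix. The linear term must be known to relative accuracy $o(\lambda^2)$, and this accuracy comes from the remainder in the concavity inequality.

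\medskip
\emph{Step 4: Induction on scales.}
Suppose that the bound on $\Psi$ holds at all scales above $\lambda$, with a large constant. Planting a rank-one spike in the coupling matrix shows that $q/\lambda$ is large at large multiples of the level $\lambda$. A jump of $q$ would force a cubic polynomial to have four roots, so $q$ passes through all intermediate values. This determines the linear coefficient up to $O(\lambda^2)$ and returns the bound on $\Psi$ with a universal constant. The same planting argument gives the lower bound in \eqref{eq:moments}.

\medskip
Throughout, $C_0$ denotes a constant depending only on $\beta_0$, whose value may change between occurrences. Since $0\le X_{N,\beta}-G_N\le\log2$ for $\beta\ge N$, we may and do assume that $\beta_0\le\beta\le N$. We write $\langle a,b\rangle=a\cdot b/N$ for $a,b\in\R^N$, and $\sd$ for standard deviation.

\section{The enriched free energy}\label{sec:enriched}
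This section introduces the model used in the proof and derives two variance bounds. Its main result is the concavity statement in Proposition~\ref{prop:concave}.

\subsection{Paths and the joint law}
For a symmetric matrix $W$ and $X\in\R^N$, set
\[
 \mathcal H(\sigma)=\tfrac12\sigma^TW\sigma+X\cdot\sigma,\qquad
 U(W,X)=\frac1\beta\log\sum_\sigma e^{\beta\mathcal H(\sigma)}.
\]
A \emph{path} $P=(t,h)$ is a pair of nonnegative, nondecreasing, right-continuous functions on $[0,\beta]$, extended by zero to negative arguments. Suppose first that $P$ is a step path with jumps $(\Delta t_j,\Delta h_j)$ at levels $y_j$. Let $z^j$ be independent standard Gaussian vectors in $\R^N$. Let $W^j$ be independent GOE matrices, normalized so that $\sigma^TW^j\sigma/2$ has covariance $N\langle\sigma,\tau\rangle^2/2$. Define
\[
 W_y=\sum_{y_j\le y}\sqrt{\Delta t_j}\,W^j,\qquad X_y=\sum_{y_j\le y}\sqrt{\Delta h_j}\,z^j,
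\]
and let $\cG_y$ be generated by the variables in these sums. Starting from $U_\beta=U(W_\beta,X_\beta)$, keep $U_y$ constant between jumps and put
\[
 U_{y_j-}=y_j^{-1}\log\E_{W^j,z^j}\exp(y_jU_{y_j}),\qquad \Phi(P)=U_{0-}/N.
\]
At $y_j=0$, the first expression means an expectation. Each $U_y$ is a convex function of $(W_y,X_y)$.

Let $\Prob$ be the law of the Gaussian variables and a spin configuration $\sigma$ with density
\begin{equation}\label{eq:density}
 \exp\Big(\beta\mathcal H(\sigma)-\int_0^\beta U_y\dd y\Big)
\end{equation}
relative to Gaussian and counting measure. This is the product of the normalized transition densities in the recursion. It is invariant under permutations of the sites and under the gauge maps $(\sigma_i,X_i,W_{ij})\mapsto(\tau_i\sigma_i,\tau_iX_i,\tau_i\tau_jW_{ij})$, where $\tau\in\{-1,1\}^N$. Two copies \emph{split at $y$} if they are conditionally independent given $\cG_y$. Let $R_y=\langle\sigma^1,\sigma^2\rangle$ for such copies, and set
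\begin{gather*}
 m_y=\E[\sigma\mid\cG_y],\qquad \Sigma_y=\Cov(\sigma\mid\cG_y),\qquad H_y=\nabla_X^2U_y,\qquad S_y=\langle m_y,m_y\rangle,\\
 q_y=\E R_y=\E S_y,\qquad \rho_y=\E R_y^2,\qquad \zeta_y^2=N^{-2}\E\Tr H_y^2.
\end{gather*}
Every moment $\E R_y^k$ is the squared norm of a martingale, so it is nonnegative and nondecreasing in $y$.

Let $\partial_b$ denote the derivative obtained by adding a multiple of $b(\sigma)$ to $\mathcal H$. Differentiating the recursion gives
\begin{equation}\label{eq:response}
 \partial_bU_y=\E[b\mid\cG_y],\qquad
 \partial_b\partial_{b'}U_y=\int_0^\beta\E\big[\Cov(b,b'\mid\cG_{y\vee z})\mid\cG_y\big]\dd z.
\end{equation}
In particular, $H_y\succeq y\Sigma_y$. Gaussian integration by parts in \eqref{eq:density} gives
\begin{equation}\label{eq:gradient}
 D\Phi(P)[\dot t,\dot h]=\frac14\int_0^\beta\big(\dot t(\beta)-\dot t(y)\rho_y\big)\dd y
 +\frac12\int_0^\beta\big(\dot h(\beta)-\dot h(y)q_y\big)\dd y.
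\end{equation}
Thus $\Phi$ increases when variance is added or is moved to a higher level. At fixed $N$ and $\beta$, these definitions and identities extend to all paths by step approximation, as in \cite[Section~2.6]{AL}. The same holds for the inequalities below that are proved for step paths. At a continuity point $y$ of $P$, It\^o's isometry for $m_y$ gives
\begin{equation}\label{eq:ito}
 q_{y'}-q_y\ge\big(N\zeta_y^2+o(1)\big)\big(h(y')-h(y)\big)\qquad(y'\downarrow y).
\end{equation}

We will need the following comparison of second derivatives:
\begin{equation}\label{eq:mixed}
 \sum_{i,j,k}\big(\partial_{\sigma_i\sigma_j}\partial_{\sigma_k}U_y\big)^2\le4N\Tr H_y^2.
\end{equation}
By \eqref{eq:response}, $\partial_b\partial_{b'}U_y=\sum_{\sigma,\tau}\pi_{\sigma\tau}(b(\sigma)-b(\tau))(b'(\sigma)-b'(\tau))$ with $\pi\ge0$. Put $n=\sigma-\tau$ and $p=\sigma+\tau$. Then $H_y=\sum\pi\,n\otimes n$, and the tensor in \eqref{eq:mixed} is the symmetrization of $\sum\pi\,p\otimes n\otimes n$ in its first two indices. Its squared norm is at most $\sum\pi\pi'(p\cdot p')(n\cdot n')^2$, which proves \eqref{eq:mixed}.

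Finally, define the susceptibilities
\[
 \hat\chi=\int_0^\beta(1-\langle\sigma,m_z\rangle)\dd z,\qquad
 \hat\chi_y=\int_0^\beta(1-\langle\sigma,m_{y\vee z}\rangle)\dd z,\qquad
 \chi=\E\hat\chi,\qquad\chi_y=\E\hat\chi_y.
\]
Equation \eqref{eq:response} shows that
\begin{equation}\label{eq:v}
 \frac{\Tr H_y}N=\E[\hat\chi_y\mid\cG_y],\qquad
 v_{y,i}:=\frac1N\sum_{j\ne i}\partial_{\sigma_i\sigma_j}m_{y,j}=\E[\hat\chi_y\sigma_i\mid\cG_y].
\end{equation}
Since $\langle\sigma,m_z\rangle$ is a conditional expectation of $R_z$,
\begin{equation}\label{eq:chi-difference}
 \sd(\hat\chi_y-\hat\chi)\le\int_0^y(\sd R_y+\sd R_z)\dd z\le2y\sqrt{\rho_y}.
\end{equation}

\subsection{Variance bounds}
The first lemma is a variant of \cite[Proposition~2.2]{AL}.

\begin{lemma}\label{lem:BL}
Let $F$ be a gauge-invariant function of $\sigma$ and the Gaussian variables. Suppose that its gradient in the standard Gaussian coordinates is $a+\int\sum_iw_{y,i}\nabla m_{y,i}\dd y$, for random vectors $a$ and $w_y$. Then
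\[
 \Var F\le\E|a|^2+\int\E\big[w_y^TH_yw_y\big]\dd y.
\]
\end{lemma}
\begin{proof}
By gauge symmetry, the law of $F$ given $\sigma$ does not depend on $\sigma$. Given $\sigma$, the negative logarithm of the density has Hessian $\mathsf Q=I+\int\nabla^2U_y\dd y$. For any vector $x$, convexity of $U_y$ and Cauchy--Schwarz give
\[
 (x\cdot\nabla F)^2\le(x^T\mathsf Qx)\Big(|a|^2+\int w_y^TH_yw_y\dd y\Big).
\]
The Brascamp--Lieb inequality $\Var F\le\E[\nabla F^T\mathsf Q^{-1}\nabla F]$ \cite{BL} completes the proof.
\end{proof}

Let $L_y=2\langle\sigma,m_y\rangle-S_y$, so that $\E[L_y\mid\cG_y]=S_y$. Taking $w_y=2(\sigma-m_y)/N$ and using $H_y\succeq y\Sigma_y$, we obtain for every interval $I$
\begin{equation}\label{eq:varL}
 \Var\int_IL_y\dd y\le4\int_I\frac{\zeta_y^2}y\dd y.
\end{equation}
We will combine this with
\begin{equation}\label{eq:sandwich}
 \E[L_z\mid\cG_y]=S_y-\langle m_y-m_z,m_y-m_z\rangle\quad(z\le y),\qquad
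 \E[L_z\mid\cG_y]\ge S_y\quad(z\ge y).
\end{equation}

\begin{lemma}\label{lem:window}
Let $0<\ell\le y$ and $a>0$. Suppose that on $[y,y+2\ell]$ either $\mathrm dh\ge a\dd z$ and $k=1$, or $\mathrm dt\ge a\dd z$ and $k=2$. With $p=\E R_{y+2\ell}^k$,
\[
 \|R_y^k\|_2\le p+C_0\Big(\frac p{Na\ell^3}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $k=1$. By \eqref{eq:ito}, $\int_y^{y+2\ell}\zeta_z^2\dd z\le p/(Na)$. Hence some $y'\in[y,y+\ell]$ satisfies $N^{-2}\E\Tr\Sigma_{y'}^2\le p/(Na\ell^3)$. The triangle inequality for the Frobenius norm gives
\[
 \|R_y\|_2\le\|R_{y'}\|_2\le N^{-1}(\E\Tr\Sigma_{y'}^2)^{1/2}+\|S_{y'}\|_2.
\]
Let $\bar L$ be the average of $L_z$ over $[y+\ell,y+2\ell]$. By \eqref{eq:sandwich}, $\|S_{y'}\|_2\le\|\bar L\|_2\le p+\sd\bar L$, and \eqref{eq:varL} bounds the last term. For $k=2$, repeat the argument with $\sigma\otimes\sigma/\sqrt N$ in place of $\sigma$. The matrix acts on this vector as a Gaussian field of variance $t/2$.
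\end{proof}

\subsection{Concavity}
Set
\[
 \cC_y=\Cov(\hat\chi,\langle\sigma,m_y\rangle),\qquad
 \omega_y=N^{-2}\E[\sigma^TH_y\sigma]\le\zeta_y\sqrt{\rho_y}.
\]

\begin{proposition}\label{prop:concave}
The function $\Phi$ is concave on the set of paths. Moreover, suppose that $P$ vanishes on $[0,s)$, with $s>0$ and $h(s)>0$. Let $\Phi''$ be the second derivative at $P$ in the direction $(0,\1_{[s,\beta]})$. Then, for every bounded $f$,
\begin{equation}\label{eq:remainder}
 \Big(\int_s^\beta f(y)(\cC_y+\omega_y)\dd y\Big)^2\le\frac{4|\Phi''|}{Ns}\int_s^\beta f(y)^2\omega_y\dd y.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: The second derivative.}
For a step path, write $\mathcal H(\sigma)=\sum_\alpha\sqrt{c_\alpha}\,z_\alpha\cdot a_\alpha(\sigma)$. Here $z_\alpha$ is a block of standard Gaussian variables at level $y_\alpha$, $c_\alpha>0$ is a jump of $t$ or $h$, and $|a_\alpha|$ does not depend on $\sigma$. Vary the $c_\alpha$ linearly with velocities $\dot c_\alpha$. The first derivative of $\mathcal H$ is $Y=\sum_\alpha\dot c_\alpha(4c_\alpha)^{-1/2}z_\alpha\cdot a_\alpha(\sigma)$. As in \eqref{eq:response},
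\[
 N\ddot\Phi=\E\ddot{\mathcal H}+\int_0^\beta\E\Var(Y\mid\cG_y)\dd y.
\]
Integration by parts in \eqref{eq:density} gives
\[
 \E[z_\alpha\cdot a_\alpha(\sigma)]=\sqrt{c_\alpha}\int_0^\beta d_\alpha(y)\dd y,\qquad
 d_\alpha(y)=|a_\alpha|^2-\1_{\{y\ge y_\alpha\}}\E[a_\alpha(\sigma^1)\cdot a_\alpha(\sigma^2)],
\]
where the two copies split at $y$. Therefore
\begin{equation}\label{eq:second}
 -N\ddot\Phi=\int_0^\beta\Big[\sum_\alpha\frac{\dot c_\alpha^2}{4c_\alpha}d_\alpha(y)-\frac12\E(Y^1-Y^2)^2\Big]\dd y.
\end{equation}

\emph{Step 2: The integrand is nonnegative.}
Two copies that split at $y$ have density
\[
 \exp\Big(\beta\mathcal H^1(\sigma^1)+\beta\mathcal H^2(\sigma^2)-\int_0^y(U_z+U_y)\dd z-\int_y^\beta(U_z^1+U_z^2)\dd z\Big).
\]
Given $(\sigma^1,\sigma^2)$, this is a log-concave function of the Gaussian coordinates, and $Y^1-Y^2$ is linear in them. The gauge map with $\tau_i=\sigma^1_i\sigma^2_i$ exchanges $\sigma^1$ and $\sigma^2$ and preserves $Y^1$ and $Y^2$. Composing it with the exchange of the copies shows that $Y^1-Y^2$ has conditional mean zero. By Brascamp--Lieb, its conditional second moment is at most the squared norm of its gradient. The expectation of that squared norm is $2\sum_\alpha\dot c_\alpha^2d_\alpha(y)/(4c_\alpha)$. This proves concavity.

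\emph{Step 3: The remainder.}
Let $c=h(s)$, and let $z$ be the field block at level $s$. For $y<s$, the integrand in \eqref{eq:second} is $(N-\Var(z\cdot\sigma))/(4c)$. Hence
\[
 N-\Var(z\cdot\sigma)\le4cN|\Phi''|/s.
\]
Put $F=\int f(y)\langle\sigma,m_y\rangle\dd y$. Lemma~\ref{lem:BL} gives $\Var(z\cdot\sigma+\theta F)\le N+\theta^2\int f^2\omega$ for every real $\theta$. Consequently
\[
 \Cov(z\cdot\sigma,F)^2\le(N-\Var(z\cdot\sigma))\int f^2\omega.
\]
Integration by parts in $z$ gives $\Cov(z\cdot\sigma,F)=\sqrt c\,N\int f(\cC+\omega)$, and \eqref{eq:remainder} follows.
\end{proof}

\section{Comparison estimates}\label{sec:comparison}
We now compare $\Phi$ with the scalar Parisi functional and with a spiked model. Let $P_{s,c}=(\1_{[s,\beta]},c\1_{[s,\beta]})$. For a path with $t(\beta)=1$, define
\[
 \Psi(P)=\Phi(P)-\Phi(P_{0,0})-\frac{h(\beta)}2,\qquad \Psi(s,c)=\Psi(P_{s,c}),\qquad
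 \fM(x)=\sup_{s\le x,\ c\le x^3}|\Psi(s,c)|.
\]
The diagonal of $W$ adds an independent $N(0,1/2)$ variable to $X_{N,\beta}$, so
\begin{equation}\label{eq:Psi-moment}
 N\lambda\Psi(\lambda,0)=\log\E e^{\lambda(X_{N,\beta}-\E X_{N,\beta})}+\lambda^2/4.
\end{equation}
If $f$ is a convex Lipschitz function of a Gaussian vector, then $s^{-1}\log\E e^{sf}$ is convex in $s$, with derivative $\Var f/2$ at zero. This is Chen's convexity theorem; see \cite[Lemma~5.2]{AL}. Thus $\Psi(s,c)$ is convex in $s$ and concave in $c$.

\subsection{Scalar estimates}
A \emph{profile} is a nondecreasing right-continuous function $p:[0,\beta]\to[0,1]$ with $p(\beta)=1$. Put $\gamma(q)=|\{y:p(y)\le q\}|$, and let $u_\gamma$ solve
\[
 \partial_qu+\tfrac12(u_{xx}+\gamma u_x^2)=0,\qquad u(1,x)=f_\beta(x):=\beta^{-1}\log(2\cosh\beta x).
\]
With $J(p)=\frac14\int_0^\beta(1-p^2)\dd y=\frac12\int_0^1q\gamma(q)\dd q$, the Parisi functional is
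\[
 \cP(p)=\Phi(0,p)-J(p)=u_\gamma(0,0)-J(p).
\]
Let $e_\beta$ be its minimum and $\gamma_\beta$ the minimizer. Let $\alpha^*_q$ be $u_x$ evaluated along the Parisi diffusion of $\gamma_\beta$, and let $b(q)$ be the mean of $u_{xx}$ along it. We use the following facts from \cite[Lemma~7.2 and its proof]{AL}, which rely on \cite{Lopatto}. For $0\le q\le1/C_0$,
\begin{equation}\label{eq:scalar-input}
 q/C_0\le\gamma_\beta(q)\le C_0q,\qquad \E(\alpha_q^*)^2=q,\qquad b(q)=1-\int_0^q\gamma_\beta.
\end{equation}
For $x\le1/C_0$, the value of $\cP$ at $\max\{x,\gamma_\beta\}$ is at most $e_\beta+C_0x^5$. For this function and for $\gamma_\beta$, the spatial derivatives of $u$ of orders one through six are bounded by $C_0$ on $q\le1/4$.

\begin{lemma}\label{lem:scalar}
Let $0<x\le1/C_0$ and $0\le c\le x^3$.
\begin{enumerate}[label=(\alph*)]
\item Some profile $p$ vanishing on $[0,x)$ satisfies $\Phi(0,p+c\1_{[x,\beta]})-J(p)\le e_\beta+c/2+C_0x^5$.
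\item Every profile satisfies $\Phi(0,p+c)-J(p)\ge e_\beta+c/2-C_0x^5$.
\item If $\cP(p)\le e_\beta+\Delta^5$, then $y/C_0\le p(y)\le C_0y$ for $C_0\Delta\le y\le1/C_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $\gamma=\max\{x,\gamma_\beta\}$. The solutions for $\gamma$ and $\g{}_\beta$ agree for $q\ge C_0x$. On $[0,C_0x]$, the second derivatives of their nonlinear terms are $O(x)$. Duhamel's formula and $b(0)=1$ give $u_{\gamma,xx}(0,0)\le1+C_0x^2$. Taylor expansion of the even function $u_\gamma(0,\cdot)$ now gives, for a standard Gaussian $Z$,
\[
 x^{-1}\log\E e^{xu_\gamma(0,\sqrt cZ)}\le u_\gamma(0,0)+\tfrac c2(1+C_0x^2)+C_0c^2,
\]
which proves (a).

For (b) and (c), let $B$ be a Brownian motion started from zero at time $-c$, and let $\alpha$ be a martingale with values in $[-1,1]$. The control representation of $u_\gamma$ \cite{ACunique} and the inequality $f_\beta(z)\ge\alpha_1z-f_\beta^*(\alpha_1)$ give
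\[
 \Phi(0,p+c)-J(p)\ge\E[\alpha_1B_1-f_\beta^*(\alpha_1)]+\frac12\int_0^1\gamma(q)(\E\alpha_q^2-q)\dd q.
\]
This is the formulation used in \cite{Mourrat}. Equality holds for $c=0$, $\gamma=\gamma_\beta$, and $\alpha=\alpha^*$. Let $\theta(q)=q+\varphi(q)$ be a piecewise affine increasing bijection from $[-c,1]$ to $[0,1]$, with $\varphi=0$ on $[1/C_0,1]$. Drive $\alpha^*$ by the Brownian motion $B^*$ defined by $B^*_{\theta(q)}=\int_{-c}^q\sqrt{\theta'}\dd B$, and take $\alpha_q=\alpha^*_{\theta(q)}$. Then $\E[\alpha_1B_1]=\int b(\theta)\sqrt{\theta'}$. Minimality of $\gamma_\beta$ gives $\int(\gamma-\gamma_\beta)(\E(\alpha^*_q)^2-q)\dd q\ge0$. Also, $\sqrt{\theta'}-\theta'\ge-(\varphi'+\varphi'^2)/2$. Integrating by parts and using \eqref{eq:scalar-input}, we obtain
\[
 \Phi(0,p+c)-J(p)-e_\beta\ge\frac c2+\frac12\int_{-c}^1\varphi\,\big(\gamma-\gamma_\beta(\theta)\theta'\big)\dd q-\frac12\int_{-c}^1\varphi'^2\dd q,
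\]
where $\gamma=0$ on $[-c,0)$. For (b), let $\varphi$ decrease linearly from $c$ to $0$ on $[-c,x]$. For (c), take $c=0$ and let $\pm\varphi$ be a tent on $[x,2x]$ whose height is a small multiple of $x^3$. If $\gamma/x$ is sufficiently large throughout $[x,2x]$, or sufficiently small throughout $[x,2x]$, the right side is at least $x^5/C_0$. This is impossible for $x\ge C_0\Delta$, and (c) follows by monotonicity.
\end{proof}

\subsection{The optimized interpolation}
Let $P$ vanish on $[0,s)$, where $0\le s\le1$. For $0\le r\le t(s)$ and a profile $p$ vanishing on $[0,s)$, define
\[
 F_r(P,p)=\Phi\big(t-r\1_{[s,\beta]},\,h+rp+\iota\big)-rJ(p),\qquad \iota(y)=N^{-10}(y-s)_+.
\]
The term $\iota$ makes the field path strictly increasing. It changes $\Phi$ by at most $N^{-8}$, and we omit such errors below. By Proposition~\ref{prop:concave}, $F_r(P,p)$ is concave in $r$ and in $P$. Equation \eqref{eq:gradient} gives Guerra's identity
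\begin{equation}\label{eq:guerra}
 \partial_rF_r(P,p)=\frac14\int_s^\beta\E(R_y-p(y))^2\dd y\ge0.
\end{equation}
The next proposition adapts the comparison method of \cite{AL}.

\begin{proposition}\label{prop:HL}
Let $r>0$ and $K=Nr$. Then $F_r(P,\cdot)$ has a minimizer. In the corresponding system, $q_y=p(y)$ and $\zeta_y^2\le1/K$ for almost every $y>s$. The defect $\cD=\int_s^\beta\Var R_y\dd y$ satisfies $\cD\le C_0K^{-1/2}$. If $s\ge1/N$, then also
\begin{equation}\label{eq:defect}
 \cD\le C_0K^{-2/3}\Big(1+\sum_{u=2^js\le1,\ j\ge0}u^{-1/3}q_{3u\wedge\beta}^{2/3}\Big)+\frac{C_0\log N}{Ks}.
\end{equation}
Finally, $\min_pF_r(P,p)-\Phi(P)=\frac14\int_0^r\cD(r')\dd r'$.
\end{proposition}
\begin{proof}
A minimizer exists by Helly's theorem. The derivative in the direction $\tilde p-p$ is $\frac r2\int(p-q)(\tilde p-p)$. Taking $\tilde p=q$ shows that $p=q$. The increments of the field path exceed $r$ times those of $q$, so \eqref{eq:ito} gives $\zeta_y^2\le1/K$. The last assertion follows from \eqref{eq:guerra} and the envelope theorem.

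To bound $\cD$, let $0<\ell\le d(y):=\frac12\min\{y-s,\beta-y\}$, and put
\[
 \Theta=q_{y+\ell}-q_{y-\ell}+(Ky\ell)^{-1/2}.
\]
Let $\bar L_-$ and $\bar L_+$ be the averages of $L_z$ over $[y-\ell,y]$ and $[y,y+\ell]$. Let $\bar m$ be the average of $m_z$ over the first interval. By \eqref{eq:sandwich},
\[
 \E[\bar L_-\mid\cG_y]+\langle m_y-\bar m,m_y-\bar m\rangle\le S_y\le\E[\bar L_+\mid\cG_y].
\]
Together with \eqref{eq:varL}, this shows that $\sd S_y$ and $\|\langle m_y-\bar m,m_y-\bar m\rangle\|_2$ are at most $C_0\Theta$. Also, $N^{-2}\E\Tr\Sigma_y^2\le(Ky^2)^{-1}\le\Theta^2$, and $2\langle\sigma-m_y,\bar m\rangle=\bar L_--\E[\bar L_-\mid\cG_y]$. Splitting $m_y$ into $\bar m$ and $m_y-\bar m$ gives $N^{-2}\E[m_y^T\Sigma_ym_y]\le C_0\Theta^2$. Hence
\[
 \Var R_y=N^{-2}\E\Tr\Sigma_y^2+2N^{-2}\E[m_y^T\Sigma_ym_y]+\Var S_y\le C_0\Theta^2.
\]
For $y\in[u,2u]$, let $\mathcal M$ be the maximal function of the measure $\mathrm dq$ restricted to $[0,3u]$. Optimizing over $\ell$ yields
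\[
 \Var R_y\le C_0\Big(\frac{\mathcal M(y)}{Ky}\Big)^{2/3}+C_0\min\Big\{1,\frac1{Kyd(y)}\Big\}.
\]
The weak-type maximal inequality gives $\int_u^{2u}\mathcal M^{2/3}\le C_0u^{1/3}q_{3u\wedge\beta}^{2/3}$. Summing over dyadic $u$ proves \eqref{eq:defect}. Using $\Var R_y\le1$ for $y\le K^{-1/2}$ gives $\cD\le C_0K^{-1/2}$.
\end{proof}

Apply \eqref{eq:guerra} and Proposition~\ref{prop:HL} with $r=1$, and use Lemma~\ref{lem:scalar}(a),(b). We find that $\Phi(P_{0,0})\le e_\beta$ and
\begin{equation}\label{eq:base}
 \fM(x)\le C_0(x^5+N^{-1/2}),\qquad 0<x\le1/C_0.
\end{equation}

\subsection{Planting a spike}
The next lemma uses the standard second-moment calculation for spiked Wigner matrices; see \cite{PWBM}.

\begin{lemma}\label{lem:plant}
Let $0<s\le y\le1/2$, $0\le c\le1$, and $0<\vartheta\le1$. Put $Q=(\1_{[s,\beta]},c\1_{[y,\beta]})$. Then
\begin{align}
 \Psi(y,c)&\le\Psi(2y,0)+yc^2+\frac{C_0\log N}{Ny},\label{eq:plant-a}\\
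 \Psi(Q)&\ge\Psi(0,2c)+\frac{\vartheta c}2-\frac{\vartheta^3}y-\frac{C_0\log N}{Ns}.\label{eq:plant-b}
\end{align}
\end{lemma}
\begin{proof}
Here $\E$ denotes Gaussian expectation. Let $W$ be GOE, let $z,u$ be independent standard Gaussian vectors, and put $\hat u=u/|u|$. For $0<\theta\le1$, set $W'=W+\theta\hat u\hat u^T$ and $z'=z+\vartheta\sqrt N\hat u$. The inner product of two independent uniform unit vectors has density at most $C_0\sqrt Ne^{-Nx^2/2}$. The likelihood ratio of $W'$ with respect to $W$ therefore has second moment at most $C_0\sqrt N$. For $\theta<1$, that of $(W',z')$ with respect to $(W,z)$ has second moment at most
\[
 C_0\sqrt N\int_{-1}^1e^{-N(1-\theta^2)x^2/2+N\vartheta^2x}\dd x\le C_0\sqrt N\exp\Big(\frac{N\vartheta^4}{2(1-\theta^2)}\Big).
\]
We also use $\frac\theta2(\hat u\cdot\sigma)^2\ge a\,\hat u\cdot\sigma-a^2/(2\theta)$, valid for every real $a$.

With $\theta=1$ and $a=\sqrt{c'}|u|$, this gives $U(W',0)\ge U(W,\sqrt{c'}u)-c'|u|^2/2$. Multiply by $y$, exponentiate, and take expectations. Choose $c'$ so that $c=c'/(1+yc')$. The right side gives $(1+yc')^{-N/2}e^{Ny\Phi(P_{y,c})}$. Cauchy--Schwarz bounds the left side by $C_0N^{1/4}e^{Ny\Phi(P_{2y,0})}$. This proves \eqref{eq:plant-a}.

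With $\theta=1-\vartheta/2$ and $a=\sqrt c(|u|-\vartheta\sqrt N)$, we get
\[
 \E U(W',\sqrt cz')\ge\E U(W,\sqrt c(z+u))-\frac{\E a^2}{2\theta}\ge N\Phi(P_{0,2c})-\frac{Nc}2(1-\vartheta)-C_0.
\]
The relative entropy of $W'$ is at most $C_0\log N$, and that of $(W',z')$ is at most $N\vartheta^3+C_0\log N$. The Gibbs variational principle, applied at levels $s$ and $y$, gives \eqref{eq:plant-b}.
\end{proof}

\section{Regularization at one scale}\label{sec:regularization}
We now fix the setting for the induction. Let $\varepsilon>0$ be smaller than a numerical constant, and fix $A\ge1$. Consider a sequence $N\to\infty$, with $\beta=\beta_N$ and $\lambda=\lambda_N$, such that
\begin{equation}\label{eq:hypothesis}
 N^{-1/6+\varepsilon}\le\lambda\le N^{-1/10},\qquad \fM(x)\le Ax^5\quad\text{for }\lambda\le x\le1/C_0.
\end{equation}
This hypothesis remains in force through Proposition~\ref{prop:improve}. Put $s=\lambda/(8A)$. Given a constant $\Lambda$, call $P$ a \emph{low path} if it vanishes on $[0,s)$, is constant on $[\Lambda\lambda,\beta]$, and satisfies
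\[
 t(s)\ge1/2,\qquad t(\beta)=1,\qquad h(s)\ge\lambda^3/2,\qquad \lambda^3\le h(\beta)\le2\lambda^3.
\]
Write $t^+(y)=t(\beta)-t(y)$ and $h^+(y)=h(\beta)-h(y)$. Constants $C$ may depend on $\beta_0,\varepsilon,A,\Lambda$. Our asymptotic statements hold along every sequence of low paths, and so hold uniformly over them.

Let $\lambda\le x\le1/C$ and $y=14^3A^2x$. Taking $c=x^3$ and $\vartheta=14Ax^2$ in \eqref{eq:plant-b} gives
\begin{equation}\label{eq:gain}
 \Psi\big(\1_{[s,\beta]},x^3\1_{[y,\beta]}\big)\ge Ax^5.
\end{equation}

To regularize a low path $P$, we change its field variance at level $s$ by at most $\lambda^3/\log^2N$. We then pass to the minimizing system of Proposition~\ref{prop:HL} with $r=N^{-1/2}$. The quantities $q_y,\rho_y,\chi$, and so on will refer to this regularized system.

\begin{proposition}\label{prop:regular}
Every low path $P$ has a regularization with the following properties.
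\begin{enumerate}[label=(R\arabic*)]
\item We have $\zeta_y^2\le N^{-1/2}$ for almost every $y>s$, $\cD\le C_0N^{-1/4}$, and $\Var\hat\chi\le CN^{-1/2}\log^3N$.
\item We have $y/C_0\le q_y\le C_0y$ for $N^{-1/20}\le y\le1/C_0$.
\item The second derivative in \eqref{eq:remainder} satisfies $|\Phi''|\le C\lambda^{-1}\log^2N$.
\item If a path $Q$ vanishes on $[0,s)$, with $t_Q(s)\ge1/2$ and $t_Q(\beta)=1$, then
\begin{align*}
 \Psi(Q)\le\Psi(P)&+\frac14\int_s^\beta(t_Q^+-t_P^+)\rho_y\dd y+\frac12\int_s^\beta(h_Q^+-h_P^+)q_y\dd y\\
 &+\frac{\chi-1}2\big(h_Q(\beta)-h_P(\beta)\big)+\frac{C\lambda^5}{\log^2N}.
\end{align*}
\item If $\Psi(P)\le B\lambda^5$, then $|\chi-1|\le B'\lambda^2$, and $q_y\ge y/B'$ for $B'\lambda\le y\le1/B'$. Here $B'$ depends only on $\beta_0,A,B$.
\end{enumerate}
By \eqref{eq:hypothesis}, the assumption in {\rm(R5)} always holds with $B=C$.
\end{proposition}
\begin{proof}
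Let $P_a$ be obtained by adding $a$ to the field variance at level $s$, where $|a|\le\lambda^3/4$.

\medskip
\emph{Step 1: Locating the optimizing profile.}
Let $r\le N^{-1/2}$ and $K=Nr$, and let $p$ minimize $F_r(P_a,\cdot)$. Put $\Delta=K^{-1/6}+\lambda^{3/5}$. We claim that
\begin{equation}\label{eq:located}
 y/C_0\le p(y)\le C_0y\qquad\text{for }C\Delta\le y\le1/C_0.
\end{equation}
We may assume that $\Delta$ is small. Moving the variance of $P_a$ up to a level of order $\lambda$, and using \eqref{eq:guerra} and Lemma~\ref{lem:scalar}(a), gives $F_r(P_a,p)\le e_\beta+C\lambda^3$. Set $r_1=\Delta^2\ge r$. Concavity in $r$ gives
\[
 F_{r_1}(P_a,p)\le F_r(P_a,p)+r_1\cD/4\le e_\beta+C\Delta^5.
\]
The left side decreases if we replace $P_a$ by $P_{s,0}$. After this replacement, apply Proposition~\ref{prop:HL} to remove the remaining matrix variance $1-r_1$. This produces a profile $\tilde p$ such that $\hat p=r_1p+(1-r_1)\tilde p$ satisfies
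\[
 F_{r_1}(P_a,p)+C_0N^{-1/2}\ge\Phi(0,\hat p)-r_1J(p)-(1-r_1)J(\tilde p)
 =\cP(\hat p)+\frac{r_1}{4(1-r_1)}\int(p-\hat p)^2.
\]
Thus $\cP(\hat p)\le e_\beta+C\Delta^5$ and $\int(p-\hat p)^2\le C\Delta^3$. Lemma~\ref{lem:scalar}(c) gives \eqref{eq:located} for $\hat p$. Since both profiles are monotone, the $L^2$ bound transfers it to $p$. Taking $K=N^{1/2}$ proves (R2).

\medskip
\emph{Step 2: The cost of regularization.}
Insert $q_y\le C(y+\Delta)$ into \eqref{eq:defect}. This gives
\[
 \cD\le CK^{-2/3}+Cs^{-1/3}K^{-7/9}+\frac{C\log N}{Ks}.
\]
Integrate over $1\le K\le N^{1/2}$, and use $\cD\le C_0K^{-1/2}$ for $K\le1$. Since $\lambda\ge N^{-1/6+\varepsilon}$, the function $\widetilde F(a)=\min_pF_{N^{-1/2}}(P_a,p)$ satisfies
\begin{equation}\label{eq:cost}
 0\le\widetilde F(a)-\Phi(P_a)\le CN^{-5/6}\log^2N\le\lambda^5/\log^2N.
\end{equation}

\emph{Step 3: The choice of $a$.}
The function $\widetilde F$ is concave. By \eqref{eq:hypothesis} and \eqref{eq:cost}, $\widetilde F(a)-\widetilde F(0)-a/2=O(\lambda^5)$. Hence $\widetilde F'=1/2+O(\lambda^2)$ on $|a|\le\lambda^3/8$. Choose $|a|\le\lambda^3/\log^2N$ at which $\widetilde F$ is twice differentiable with $|\widetilde F''|\le C\lambda^{-1}\log^2N$, and let $p$ be a minimizer there. The concave function $a'\mapsto F_r(P_{a'},p)$ touches $\widetilde F$ from above at $a$. This proves (R3) and shows that $\chi=1+O(\lambda^2)$.

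For (R4), use $\Phi(Q)\le F_r(Q,p)$ and bound the right side by the tangent at $P_a$. Then apply \eqref{eq:gradient} and \eqref{eq:cost}. For the first claim of (R5), take $Q=P_{s,h(\beta)\pm\lambda^3}$ in (R4). For the second, take the path in \eqref{eq:gain}. This gives
\[
 Ax^5\le(B+1)\lambda^5+\tfrac12x^3yq_y+2x^3|\chi-1|,
\]
and the claim follows when $x/\lambda$ is large.

\medskip
\emph{Step 4: The variance of $\hat\chi$.}
Only the last bound in (R1) remains. Since $2\langle\sigma,m_z\rangle=L_z+S_z$, by \eqref{eq:varL} it suffices to bound $\Var\int_s^\beta S_z\dd z$. Divide $[s,\beta]$ into $2^n$ equal cells, where $n=\lceil3\log_2N\rceil$. Let $z_k$ be their left endpoints, and let $\mathsf D_k$ be the martingale difference operators of the filtration $(\cG_{z_k})$. Then
\[
 \int_s^\beta(S_z-q_z)\dd z=\sum_k\mathsf D_k\int_{z_k}^\beta L_z\dd z+\sum_k\int_{z_k}^{z_{k+1}}\big(S_z-\E[S_z\mid\cG_{z_k}]\big)\dd z.
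\]
The terms in each sum are orthogonal. The second sum has variance at most $\beta^22^{-n}\le1/N$. Each $[z_k,\beta]$ is a union of at most $n+1$ dyadic intervals. The first sum therefore has variance at most $(n+1)\sum_I\Var\int_IL_z\dd z$, where $I$ runs over all dyadic intervals. By \eqref{eq:varL}, this is at most $CN^{-1/2}\log^3N$.
\end{proof}

\section{The equation of state}\label{sec:state}
This section derives the cubic equation for the overlap. We work in the regularized system of a low path, and $t,h$ now denote the regularized paths. Thus $t\ge1/3$ and $h\le4\lambda^3$ on $[s,\beta]$.

By (R1) and Markov's inequality, we can fix a level $T\in[N^{-\varepsilon/100},2N^{-\varepsilon/100}]$ such that
\begin{equation}\label{eq:T}
 \zeta_T^2\le N^{-1/2},\qquad\Var R_T\le N^{-1/5},\qquad q_{T+N^{-1/8}}-q_T\le N^{-1/9}.
\end{equation}
Call a pair $(y,\bq)$ \emph{admissible} if $\zeta_y^2\le N^{-1/2}$ and
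\[
 s<y\le C\bq,\qquad\lambda+q_y\le\bq\le CT^{10},\qquad\Var R_y\le CT^{20}\bq^2,\qquad\E R_y^4\le C\bq^4.
\]
Note that $N^{-1/2}\le N^{-3\varepsilon}\bq^3$.

\begin{proposition}\label{prop:state}
There is a number $\kappa_N\in[1/C_0,C_0]$, depending on the system but not on $y$, with the following property. For every admissible pair, writing $q=q_y$,
\begin{equation}\label{eq:state}
 (1-t(y)\chi^2)q+\int_0^y\big(t(y)(q^2-2qq_z)+t(z)\rho_z\big)\dd z=h(y)+\cN_y+O(|\cC_y|)+o(\bq^3),
\end{equation}
where $0\le\cN_y\le CT^{-4}\bq^3$. If $t(y)\ge1-\lambda$, then $\cN_y=\kappa_Nq^3+o(\bq^3)$.
\end{proposition}

The term $\cN_y$ is the mean-square error made by approximating a magnetization linearly in its cavity field. We first estimate this error, and then derive \eqref{eq:state} by integration by parts.

\subsection{Resampling one site}
Fix an admissible pair, and abbreviate $t=t(y)$ and $h=h(y)$. For a site $i$, put
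\[
 g^i=\big(h^{-1/2}X_{y,i},\ (N/t)^{1/2}(W_{y,ij})_{j\ne i}\big).
\]
This vector is indexed by $\{0,\dots,N\}\setminus\{i\}$ and is standard Gaussian under the reference measure. For $y\le z\le T$, regard a $\cG_z$-measurable variable as a function of $g^i$, freezing the Gaussian coordinates orthogonal to it. Let $\nabla$ be the gradient in this variable. Let $\E_g$ and $\|\cdot\|_g$ be the mean and $L^2$ norm when $g^i$ is replaced by a new standard Gaussian vector $g$. Where this distinction matters, we display the argument $g$.

By \eqref{eq:density}, the conditional law of $g^i$ given the frozen coordinates has density proportional to $e^{V_z}$ relative to Gaussian measure, where $V_z=\int_0^z(U_z-U_{z'})\dd z'$. This function is $C_0T$-Lipschitz. Gaussian concentration shows that the density is $1+o(1)$ outside a set of probability smaller than any power of $N$. Thus
\begin{equation}\label{eq:change}
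 \E\E_gF=(1+o(1))\E F+O(N^{-10})
\end{equation}
for nonnegative $F$ with polynomially bounded moments. The same holds when we resample any group of coordinates attached to at most two sites. We therefore write $\|\cdot\|_2$ for the norm under any of these laws, and discard events of superpolynomially small probability.

Define $\mu_z=(\sqrt h,\sqrt{t/N}(m_{z,j})_{j\ne i})$ and $\bmu_z=\E_g\mu_z$. By \eqref{eq:response},
\begin{equation}\label{eq:rank-one}
 \nabla U_z=m_{z,i}\bmu_z+\xi_z,\qquad
 \xi_z=m_{z,i}(\mu_z-\bmu_z)+\big(0,\sqrt{t/N}(\Sigma_{z,ij})_{j\ne i}\big).
\end{equation}
Site symmetry, \eqref{eq:mixed}, (R1), the Poincar\'e inequality, and $H_z\succeq z\Sigma_z$ give, for $z=y$, $z=T$, and almost every $z$ in between,
\begin{equation}\label{eq:small}
 \|\nabla\mu_z\|_2+\|\mu_z-\bmu_z\|_2\le CN^{-1/4},\qquad\|\xi_z\|_2\le CN^{-1/4}/z.
\end{equation}
Let $\delta(u)=g^i\cdot u-\operatorname{div}u$. We define the cavity field and the residual by
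\[
 Z_i=\delta(\mu_y)=X_{y,i}+\sum_{j\ne i}W_{y,ij}m_{y,j}-tv_{y,i},\qquad
 r_i=m_{y,i}-\chi_yZ_i,\qquad\cN_y=\E r_i^2.
\]
The Gaussian bound $\|\delta(u)\|_g^2\le\|u\|_g^2+\|\nabla u\|_g^2$ gives
\begin{equation}\label{eq:Z}
 \|Z_i-\bmu_y\cdot g^i\|_2\le CN^{-1/4}.
\end{equation}

\subsection{The nonlinear part}
Let $\He_d$ be the normalized Hermite polynomials. Let $\Pi$ be the projection, in the variable $g$, onto Hermite degrees at least three. We identify its range isometrically with the symmetric tensors in $\bigoplus_{d\ge3}(\R^N)^{\otimes d}$, and denote the inner product there by $(\cdot,\cdot)$.

\begin{lemma}\label{lem:tensor}
For a Lipschitz function $f(g)$ and a unit vector $e$, let $\nabla^\perp f$ be the part of $\nabla f$ orthogonal to $e$, and put $c=\E_g[\partial_ef\,\He_3(e\cdot g)]$. There is a tensor $\Theta=\Theta(f,e)$ such that
\[
 |\Theta|\le\|\partial_ef\|_g,\qquad|\Pi\partial_ef-\Theta|\le2\|\nabla^\perp f\|_g.
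\]
For two such pairs $(f,e)$ and $(f',e')$,
\[
 |(\Theta,\Theta')|\le|e\cdot e'|^3|\Theta||\Theta'|,\qquad
 |(\Theta,\Theta')-cc'(e\cdot e')^3|\le(e\cdot e')^4|\Theta||\Theta'|.
\]
\end{lemma}
\begin{proof}
Let $f_n$ be the symmetric Hermite tensors of $f$, and let $\mathsf P_j$ project the $j$th index onto $e$. The degree-$d$ tensor of $\partial_ef$ is $F_d=\sqrt{d+1}\,f_{d+1}(e,\cdot)$. By symmetry, $|(I-\mathsf P_j)F_d|^2\le(d+1)|(I-\mathsf P_1)f_{d+1}|^2$. The sum of the right side over $d$ is at most $\|\nabla^\perp f\|_g^2$. Take $\Theta_3=\mathsf P_1\mathsf P_2\mathsf P_3F_3=ce^{\otimes3}$, and $\Theta_d=\mathsf P_1\mathsf P_2\mathsf P_3\mathsf P_4F_d$ for $d\ge4$.
\end{proof}

Let $c_1>0$ be a small constant, and put $\Omega_z=\{|\bmu_z|^2\ge c_1z\}$ and $e_z=\bmu_z/|\bmu_z|$. Define
\[
 a_i=\1_{\Omega_T}|\bmu_T|^{-4}\,\E_g\big[\partial_{e_T}U_T\,\He_3(e_T\cdot g)\big],\qquad\text{so that}\quad|a_i|\le CT^{-2}.
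\]

\begin{lemma}\label{lem:nonlinear}
We have $\|\Pi m_{y,i}\|_2\le CT^{-2}\bq^{3/2}$. If $t\ge1-\lambda$, then
\[
 \|\Pi m_{y,i}\|_2=q^{3/2}\,\|\E[a_i\mid\cG_y]\|_2+o(\bq^{3/2}).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: An exact representation.}
Put $D_z(g)=U_z(g)-U_z(g^i)$. At a jump of a step path at level $y_j>y$, the recursion gives
\[
 \E\big[e^{y_jD_{y_j}(g)}m_{y_j,i}(g)\mid\cG_{y_j-}\big]=e^{y_jD_{y_j-}(g)}m_{y_j-,i}(g).
\]
Summing these identities yields
\begin{equation}\label{eq:representation}
 m_{y,i}(g)=\E\Big[m_{T,i}(g)e^{TD_T}-\int_0^Tm_{y\vee z,i}(g)\,D_{y\vee z}\,e^{zD_{y\vee z}}\dd z\Bigm|\cG_y\Big].
\end{equation}
The expression in brackets is $m_{T,i}(g)$ plus an integral of terms $m_{z,i}(g)\psi(D_z(g))$, where $y\le z\le T$ and $|\psi(D)|\le|D|e^{T|D|}$. The integration is against a measure $\nu$ on $z$ with $\int z^{-1}\dd\nu\le C\log N$ and $\nu([0,x])\le x$ for $x<T$.

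For a tensor $\Theta$, we have $\|\E[\Theta\mid\cG_y]\|_2^2=\E(\Theta,\Theta')$, where the prime denotes a copy split at $y$. Put $\bar R_z=\bmu_z\cdot\bmu_z'$. It differs from $t\langle m_z,m_z'\rangle$ by at most $h+1/N+2|\mu_z-\bmu_z|+2|\mu_z'-\bmu_z'|$. Also, $\langle m_z,m_z'\rangle$ is a conditional expectation of $R_y$.

\medskip
\emph{Step 2: The terms containing $\psi$.}
Apply the Poincar\'e inequality to \eqref{eq:rank-one}, first in the directions orthogonal to $e_z$ and then along $e_z$. This gives
\[
 |U_z(g)-\E_gU_z|\le|\bmu_z|(1+|e_z\cdot g|)+\eta(g),\qquad\|\eta\|_g\le C_0\|\xi_z\|_g.
\]
Let $\tilde\psi$ be $\psi$ truncated at $\pm|\bmu_z|\log N$. The last display, at $g$ and at $g^i$, shows that $\|\psi(D_z)-\tilde\psi(D_z)\|_2\le CN^{-1/4}/z$.

For $z\ge\lambda^{4/5}$, (R5) gives $q_{z/2}\ge z/C$. If $c_1$ is small enough, \eqref{eq:sandwich}, \eqref{eq:varL} on $[z/2,z]$, and Chebyshev's inequality give
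\[
 \Prob\{S_z\le15c_1z\}\le CN^{-1/2}z^{-4}.
\]
On $\Omega_z^c$, either $S_z\le15c_1z$ or $|\mu_z-\bmu_z|^2\ge c_1z$. By site symmetry and \eqref{eq:small},
\begin{equation}\label{eq:bad}
 \E[m_{z,i}^2\1_{\Omega_z^c}]\le Cz\,\Prob\{S_z\le15c_1z\}+CN^{-1/2}/z.
\end{equation}
Hence $\|m_{z,i}\tilde\psi(D_z)\1_{\Omega_z^c}\|_2\le C(N^{-1/4}/z+z\1_{\{z\le\lambda^{4/5}\}})\log N$.

On $\Omega_z$, let $f$ be a primitive of $\tilde\psi$, evaluated at $D_z$ and divided by $|\bmu_z|$. By \eqref{eq:rank-one}, both $|\partial_{e_z}f-m_{z,i}\tilde\psi(D_z)|$ and $|\nabla^\perp f|$ are at most $|\xi_z|\log N$. Lemma~\ref{lem:tensor} therefore replaces $\Pi(m_{z,i}\tilde\psi(D_z))$ by a multiple $\Theta$ of $\Theta(f,e_z)$ satisfying $|\Theta|\le|\bmu_z|\,\|m_{z,i}\|_g\log N$. The error is $O(\|\xi_z\|_g\log N)$. Set $\Theta=0$ off $\Omega_z$. H\"older's inequality, $|m_{z,i}|\le1$, and $q_z\le C_0T$ give
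\[
 \E(\Theta,\Theta')\le\frac{C\log^2N}{z^2}\,\E\big[|\bar R_z|^3\|m_{z,i}\|_g\|m'_{z,i}\|_g\big]
 \le\frac{C\log^2N}{z^2}\big(\bq^3T^{1/4}+N^{-1/2}\big).
\]
Integrating these bounds against $\nu$, we find that the terms containing $\psi$ contribute at most
\[
 C\big(\bq^{3/2}T^{1/8}+N^{-1/4}+\lambda^{8/5}\big)\log^2N=o(\bq^{3/2})
\]
to $\|\Pi m_{y,i}\|_2$.

\medskip
\emph{Step 3: The main term.}
On $\Omega_T$, apply Lemma~\ref{lem:tensor} with $f=U_T/|\bmu_T|$. By \eqref{eq:rank-one}, \eqref{eq:small}, and \eqref{eq:bad}, the resulting tensor $\Theta$ approximates $\Pi m_{T,i}$ within $CT^{-2}N^{-1/4}=o(\bq^{3/2})$. Since $|\Theta|\le CT^{-1/2}$, we have $\E(\Theta,\Theta')\le CT^{-4}\E|\bar R_T|^3\le CT^{-4}\bq^3$. This proves the first claim. Moreover,
\[
 \big|\E(\Theta,\Theta')-\E[a_ia_i'\bar R_T^3]\big|\le CT^{-5}\E\bar R_T^4\le CT^{-5}(\bq^4+N^{-1/2})=o(\bq^3).
\]
If $t\ge1-\lambda$, admissibility gives $\E|\bar R_T^3-q^3|\le CT^{10}\bq^3$. Thus $\E(\Theta,\Theta')=q^3\E[a_ia_i']+o(\bq^3)$, as required.
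\end{proof}

We next show that the coefficient $a_i$ is asymptotically deterministic.

\begin{lemma}\label{lem:coefficient}
There is a deterministic $a_N$, independent of $y$, such that $\|a_i-a_N\|_2=o(1)$ whenever $t\ge1-\lambda$.
\end{lemma}
\begin{proof}
We omit the subscript $T$ from $U,m,W,\mu,\bmu$. Write $F\approx F'$ if $\|F-F'\|_2\le N^{-c}$ for a numerical constant $c>0$. Since $\varepsilon$ is small, this relation survives multiplication by variables whose moments are bounded by fixed powers of $T^{-1}$. By \eqref{eq:T} and \eqref{eq:small}, $|\bmu|^2\approx q_T$. Integration by parts and \eqref{eq:rank-one} give
\[
 \alpha_i:=\frac2{\sqrt{q_T}}\E_g\Big[(U-\E_gU)\He_4\Big(\frac{\bmu\cdot g}{\sqrt{q_T}}\Big)\Big]
 \approx\E_g\Big[m_i\He_3\Big(\frac{\bmu\cdot g}{\sqrt{q_T}}\Big)\Big]\approx q_T^{3/2}a_i.
\]

\emph{Step 1: The coefficient does not depend on the site.}
Consider $\alpha_1$ as a function of all standard Gaussian coordinates attached to sites $1$ and $2$. It does not depend on $g^1$. Its gradient in the later increments at site $1$ is $\approx0$, since these have variance at most $\lambda$. For site $2$, \eqref{eq:rank-one} expresses the gradient of $U$ through $m_2$, $\mu$, and an error of norm $O(N^{-1/4}/T)$. By \eqref{eq:small}, resampling $g^1$ changes $m_2$ and $\mu$ by $O(N^{-1/4})$. Hence the gradient of $U-\E_gU$ at site $2$ is $\approx0$. The gradient of $\bmu$ is $\approx0$ by \eqref{eq:mixed}. By the Poincar\'e inequality, $\alpha_1$ is $\approx$ its Gaussian average over both sites. This average is symmetric in the two sites, so $\alpha_1\approx\alpha_2$.

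\medskip
\emph{Step 2: A concentrated statistic.}
Let $\varphi$ be $\He_3$ truncated at $\pm\log^3N$. For $z\ge T$, put
\[
 F_{z,i}=m_{z,i}\,\varphi\big(q_T^{-1/2}((Wm_z)_i-\chi_Tm_{z,i})\big),\qquad\bar F_z=\frac1N\sum_iF_{z,i}.
\]
The operator norm of $W$ has bounded moments, because its drift under $\Prob$ has operator norm at most $\Lambda\lambda$. Let $\ell=N^{-1/8}$. By \eqref{eq:T}, $\bar F_T\approx\ell^{-1}\int_T^{T+\ell}\bar F_z\dd z$. Lemma~\ref{lem:BL} and $\|H_z\|_{\rm op}^2\le\Tr H_z^2$ bound the variance of this average by $CT^{-2}(N^{-1}+N^{-1/4}/\ell)$. Thus $\bar F_T\approx f_N:=\E\bar F_T$.

\medskip
\emph{Step 3: Identification.}
By \eqref{eq:v}, \eqref{eq:chi-difference}, (R1), and \eqref{eq:T}, we have $v_{T,i}\approx\chi_Tm_i$. Apply the argument for \eqref{eq:Z} at level $T$. Since the increments after $y$ have variance at most $\lambda$, it gives $(Wm)_i-\chi_Tm_i\approx\bmu\cdot g^i$. Hence $F_{T,i}\approx m_i\He_3(\bmu\cdot g^i/\sqrt{q_T})$.

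We have $\|\nabla V_T\|_4\le CT(\rho_T+h)^{1/4}\le CT^{3/2}$ and $\|m_i\|_4\le CT^{1/4}$. By the $L^4$ Poincar\'e inequality and H\"older's inequality, the conditional mean of $F_{T,i}$ given the frozen coordinates is therefore $\alpha_i+O(T^{7/4})$ in $L^2$. It follows that
\[
 \|\alpha_2-f_N\|_2^2\le\E[(\alpha_2-f_N)(F_{T,2}-f_N)]+CT^{7/4}\|\alpha_2-f_N\|_2.
\]
In the expectation, replace $\alpha_2$ by $\alpha_1$ using Step~1. Then replace $F_{T,2}$ by $\bar F_T$ using site symmetry. By Step~2, the result is $O(N^{-c})$. Thus $\|\alpha_2-f_N\|_2\le CT^{7/4}$, and we may take $a_N=q_T^{-3/2}f_N$.
\end{proof}

\subsection{The linear part}
\begin{lemma}\label{lem:linear}
We have $\cN_y^{1/2}=(1+o(1))\|\Pi m_{y,i}\|_2+o(\bq^{3/2})$.
\end{lemma}
\begin{proof}
By \eqref{eq:Z}, we may replace $r_i$ by $\tilde r_i=m_{y,i}-\chi_y\bmu_y\cdot g^i$. Gauge symmetry makes this an odd function of $g^i$. It therefore suffices to bound its linear Hermite coefficient $w^i=\E_g[\tilde r_ig]$, which we extend by zero to a vector indexed by $\{0,\dots,N\}$.

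Let $\nabla_j$ and $\delta_j$ refer to $g^j$. Bessel's inequality and \eqref{eq:small} give $\|\nabla_2w^1\|_2\le CN^{-1/4}$. The Gaussian average of $w^1$ over $g^2$ agrees with that of $w^2$ over $g^1$, except in coordinates $1$ and $2$. Those coordinates are $O(N^{-1/2})$ by site symmetry. Hence $\|w^1-w^2\|_2\le CN^{-1/4}$. Put $\mathsf w=\|w^1\|_2$ and $\mathsf r=\|\tilde r_1\|_2$. Using \eqref{eq:change} to pass between the two laws, we obtain
\begin{align*}
 \mathsf w^2&=\E[\tilde r_2\,\delta_2(w^2)]+o(\mathsf{rw})+O(N^{-10})\\
 &=\E[\tilde r_2\,\delta_2(w^1)]+o(\mathsf{rw})+O(N^{-1/4}\mathsf r+N^{-10})\\
 &=\E[w^1\cdot\nabla_2\tilde r_2]+o(\mathsf{rw})+O(N^{-1/4}\mathsf r+N^{-10}).
\end{align*}
We may replace the index $2$ in the last expectation by an average over all sites, at a cost $O(\mathsf w^2/N+\mathsf{rw}/N)$. By \eqref{eq:v} and \eqref{eq:small}, up to $O(N^{-1/4})$ in $L^2$,
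\[
 \frac1N\sum_j\nabla_j\tilde r_j=\Big(\sqrt h\,\E[\hat\chi_y-\chi_y\mid\cG_y],\ \sqrt{t/N}\,\E[(\hat\chi_y-\chi_y)\sigma\mid\cG_y]\Big).
\]
The norm of this vector is at most $2\sd\hat\chi_y$, which is $o(\bq^{3/2})$ by \eqref{eq:chi-difference} and (R1). Thus $\mathsf w=o(\mathsf r+\bq^{3/2})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:state}]
The preceding lemmas give $\cN_y\le CT^{-4}\bq^3$. For $t\ge1-\lambda$, they give
\begin{equation}\label{eq:N}
 \cN_y^{1/2}=(1+o(1))|a_N|q^{3/2}+o(\bq^{3/2}).
\end{equation}

\emph{Step 1: Integration by parts.}
Omit the subscript $y$ from $m,v,\mu,V$, and put $k_i=\mu\cdot\nabla V$. Under $\Prob$, we have $\E[F\delta(u)]=\E[u\cdot\nabla F+Fu\cdot\nabla V]$. Also, $\partial_j\delta(u)=u_j+\delta(\partial_ju)$ and $\|\nabla V\|_2\le Cy\bq$. These identities, site symmetry, and \eqref{eq:small} give
\begin{align*}
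 \E[m_iZ_i]&=h\chi_y+t\,\E\langle v,m\rangle+\E[m_ik_i],\\
 \E Z_i^2&=h+tq+\E[Z_ik_i]+O(N^{-1/2}+N^{-1/4}y\bq).
\end{align*}
Moreover, $\E[r_ik_i]=O(\cN_y^{1/2}y\bq)=o(\bq^3)$. By \eqref{eq:v} and \eqref{eq:chi-difference},
\[
 \E\langle v,m\rangle=\chi_yq+\cC_y+O(y\bq\sd R_y)=\chi_yq+\cC_y+o(\bq^3).
\]
Expanding the square in $\cN_y$ therefore gives
\[
 \cN_y=(1-t\chi_y^2)q-\chi_y^2h-\chi_y\E[m_ik_i]+O(|\cC_y|)+o(\bq^3).
\]
For $z\le y$, let $\sigma^z$ be the spin of a copy split at $z$. Differentiating $V$ gives
\[
 \E[m_ik_i]=\int_0^y\Big(t\,\E\langle\sigma^y,m\rangle^2-t(z)\,\E\langle\sigma^z,m\rangle^2\Big)\dd z+O(yh).
\]
We have $0\le\rho_z-\E\langle\sigma^z,m\rangle^2\le N^{-1}(\rho_z\E\Tr\Sigma_y^2)^{1/2}\le\sqrt{\rho_z}\sd R_y=o(\bq^2)$. Thus
\[
 \E[m_ik_i]=\int_0^y\big(tq^2-t(z)\rho_z\big)\dd z+o(\bq^3).
\]
Finally, substitute $\chi_y=\chi-\int_0^y(q-q_z)\dd z$ and use $\chi=1+O(\lambda^2)$. This proves \eqref{eq:state}.

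\medskip
\emph{Step 2: The size of the cubic coefficient.}
By (R1), there is a level $y\in[T^{10},2T^{10}]$ with $\Var R_y\le N^{-1/5}$ and $\zeta_y^2\le N^{-1/2}$. By (R2), $(y,2q_y)$ is admissible, and $t(y)\ge1-\lambda$. At this level, $|\cC_y|\le\sd\hat\chi$, and \eqref{eq:state} reduces to
\[
 \cN_y=\int_0^y(q_y-q_z)^2\dd z+o(y^3).
\]
By (R2), both this quantity and $q_y^3$ lie between $y^3/C_0$ and $C_0y^3$. Equation \eqref{eq:N} now shows that $\kappa_N=a_N^2$ lies in $[1/C_0,C_0]$.
\end{proof}

\section{Induction on scales}\label{sec:induction}
To apply the equation of state, we spread some of the variance over an interval of levels. A low path has a \emph{window of size $w$} on $[a,b]\subset[\lambda,\Lambda\lambda]$ if $h$ and $t$ are affine on $(a,b)$ and increase there by $w\lambda^3$ and $w^2\lambda^2$, respectively. We require $0<w\le1/4$ and $b-a\ge\lambda/\log^2N$. The window is \emph{final} if the path is constant from $b$ on. Variance that we do not explicitly place at a higher level is understood to be at level $s$.

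\subsection{Overlaps in a window}
\begin{lemma}\label{lem:admissible}
Let $P$ have a window of size $w$ on $[a,b]$, and put $\theta=\lambda/(w\log^2N)$.
\begin{enumerate}[label=(\alph*)]
\item If $\theta\le N^{-1/20}$, every subinterval of length $\lambda/\log^3N$ contains a level $y$ such that $(y,\bq)$ is admissible and $\cC_y=o(\bq^3)$, where $\bq=q_y+\lambda+\theta$.
\item If the window is final, then $\rho_y\le C(\lambda+\theta)^2$ for $y\le b-\lambda/\log^3N$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (R1), (R2), and monotonicity, $\rho_y\le CN^{-1/10}$ throughout the window. Put $\ell=\lambda N^{-\varepsilon}$, and divide the subinterval into blocks of length $5\ell$. The total increase of $\log(q+\lambda)$ is at most $\log N$. On some block, $q$ therefore increases by at most $N^{-\varepsilon/2}(q+\lambda)$. Let $I$ be the first fifth of this block.

We have $N\lambda^6\ge N^{6\varepsilon}$ and $w\ge\lambda/(\bq\log^2N)$. Hence
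\[
 (Nh'\ell^3)^{-1}\le N^{-2\varepsilon}\bq,\qquad(Nt'\ell^3)^{-1}\le\bq^2.
\]
Lemma~\ref{lem:window} now gives $\Var R_y\le CN^{-\varepsilon/2}\bq^2$ and $\E R_y^4\le C\bq^4$ on $I$. So almost every $y\in I$ is admissible. By \eqref{eq:ito}, the average of $\zeta_y^2$ over $I$ is at most $N^{-4\varepsilon}\lambda^2\bq^2$. The average of $\omega_y$ is thus at most $CN^{-2\varepsilon}\lambda\bq^2$. Apply \eqref{eq:remainder} and (R3) with $f=\ell^{-1}\1_I\operatorname{sign}(\cC+\omega)$. This gives
\[
 \Big(\frac1\ell\int_I|\cC_y+\omega_y|\dd y\Big)^2\le\frac{C\log^2N}{N\lambda^2\ell}\,N^{-2\varepsilon}\lambda\bq^2=o(\lambda^4\bq^2),
\]
which proves (a).

For (b), we may assume that $\theta\le N^{-1/20}$. Choose $y$ as in (a), in the last subinterval. Since $|1-t(y)\chi^2|\le C\lambda^2$, Proposition~\ref{prop:state} gives $\kappa_Nq_y^3\le C\lambda\bq^2+o(\bq^3)$. Thus $\bq\le C(\lambda+\theta)$, and (b) follows by monotonicity.
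\end{proof}

As a first consequence, a small window has a small effect on the free energy.

\begin{lemma}\label{lem:short}
Let $0<w\le1/4$ be fixed. Let $P$ be a low path with $h(\beta)=c$, $h^+(s)\le w\lambda^3$, and $t^+(s)\le w^2\lambda^2$. Then
\[
 \Psi(P)\le\Psi(s,c)+(Cw+o(1))\lambda^5,
\]
where $C$ does not depend on $w$.
\end{lemma}
\begin{proof}
Let $n=\lceil\log_2N\rceil$, $P_0=P$, and $P_n=P_{s,c}$. For $0<j<n$, let $P_j$ have total field $c$ and a single window of size $w_j=2^{-j}w$, placed on $\Lambda\lambda+[j-1,j]\lambda/\log^2N$. Apply (R4) at $P_j$ with $Q=P_{j-1}$. The integrands are positive only below the window of $P_j$, where Lemma~\ref{lem:admissible}(b) applies. Hence
\[
 \Psi(P_{j-1})-\Psi(P_j)\le C\lambda^5(w_j+\log^{-2}N).
\]
For $j=n$, the same bound follows from $q_y,\rho_y\le1$. Summing over $j$ completes the proof.
\end{proof}

The next lemma rules out jumps of the overlap.

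\begin{lemma}\label{lem:limit}
Let $a,b,w$ be fixed, and consider low paths with a final window of size $w$ on $[a\lambda,b\lambda]$. Every subsequence has a further subsequence along which
\[
 (1-\chi^2)/\lambda^2\to\tau,\qquad q_{\lambda y}/\lambda\to\fq(y),\qquad\rho_{\lambda y}/\lambda^2\to\fq(y)^2\qquad(a<y<b).
\]
The function $\fq$ is continuous and positive on $(a,b)$, and
\begin{equation}\label{eq:limit}
 \fq(y)\le C_0y,\qquad-C_0y^2\le\tau\le\frac2{\fq(y)}+a\fq(y)+C_0\fq(y)^2.
\end{equation}
\end{lemma}
\begin{proof}
Use (R5), Lemma~\ref{lem:admissible}(b), and Helly's theorem to extract limits $\tau$, $\kappa$, $\fq$, and $\mathfrak p$ of the rescaled quantities. Here $\mathfrak p(z)$ is the limit of $t(\lambda z)\rho_{\lambda z}/\lambda^2$. Let $\mathfrak d(y)$ and $\mathfrak h(y)$ be the limits of $(1-t(\lambda y))/\lambda^2$ and $h(\lambda y)/\lambda^3$. On $(a,b)$, $\mathfrak d\in[0,1]$ is decreasing and $\mathfrak h\in[1/2,2]$ has positive constant slope. By Lemma~\ref{lem:admissible}(a) and Proposition~\ref{prop:state}, $\mathfrak p=\fq^2$ almost everywhere on $(a,b)$. Moreover, for every $y\in(a,b)$, both $\fq(y-)$ and $\fq(y+)$ are roots of
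\[
 G_y(x)=(\tau+\mathfrak d(y))x+\int_0^y\big(x^2-2x\fq(z)+\mathfrak p(z)\big)\dd z-\mathfrak h(y)-\kappa x^3.
\]
These roots are positive, since $\fq(y-)=0$ would give $G_y(0)=-\mathfrak h(y)$. For $y<y'$ and $x\ge0$,
\[
 G_{y'}(x)-G_y(x)\le\int_y^{y'}(x-\fq(z))^2\dd z-\big(\mathfrak h(y')-\mathfrak h(y)\big).
\]
Take $x=\fq(y'-)$ and let $y'\downarrow y$. The right side is eventually negative, so $G_y$ is positive at points arbitrarily close to $\fq(y+)$ on its right. In the same way, $G_y$ is negative at points arbitrarily close to $\fq(y-)$ on its left. Since $G_y(\pm\infty)=\mp\infty$, the inequality $\fq(y-)<\fq(y+)$ would give this cubic four distinct roots. Thus $\fq$ is continuous, and $G_y'(\fq(y))\ge0$.

Put $x=\fq(y)$. The integral in $G_y(x)$ lies between $-ax^2$ and $2yx^2$. Therefore $G_y(x)=0$ and $G_y'(x)\ge0$ give
\[
 3\kappa x^2-2yx\le\tau+\mathfrak d(y)\le2/x+ax+\kappa x^2.
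\]
Since $1\le a<y$ and $\kappa\in[1/C_0,C_0]$, this implies \eqref{eq:limit}.
\end{proof}

\subsection{Improving the constant}
\begin{proposition}\label{prop:improve}
Under \eqref{eq:hypothesis}, $\limsup_{N\to\infty}\fM(\lambda)/\lambda^5\le C_0$, where $C_0$ depends on neither $A$ nor $\varepsilon$.
\end{proposition}
\begin{proof}
Convexity in the level, \eqref{eq:hypothesis}, and \eqref{eq:plant-a} give, for $c\le2\lambda^3$,
\begin{equation}\label{eq:outer}
 \Psi(s,c)\le\Psi(0,c)+\lambda^5,\qquad\Psi(s,c)\le\Psi(2s,0)+o(\lambda^5)\le\lambda^5.
\end{equation}

\emph{Step 1: The lower bound.}
Let $P$ have total field $2\lambda^3$ and a single window, of size $w$, on $[\lambda,\Lambda\lambda]$. Given $\Lambda$, choose $w$ so small that Lemma~\ref{lem:short} gives
\[
 \Psi(P)\le\Psi(s,2\lambda^3)+\lambda^5\le2\lambda^5.
\]
Then (R5) holds with $B'$ independent of $\Lambda$. Choose $\Lambda$ large in terms of $B'$, and apply Lemma~\ref{lem:limit}. Near $y=1$, we have $\fq\le C_0$. Near $y=\Lambda$, (R5) gives $\fq\ge C_0+1$. By continuity, $\fq$ takes the value $C_0+1$. Evaluating \eqref{eq:limit} at that level shows that $\tau$ is bounded above by a constant depending only on $\beta_0$. Thus $\chi\ge1-C_0\lambda^2$. Now (R4) with $Q=P_{s,0}$ gives
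\[
 0\le\Psi(s,0)\le\Psi(P)+C_0\lambda^5\le\Psi(0,2\lambda^3)+C_0\lambda^5.
\]
Since $\Psi(0,\cdot)$ is concave and vanishes at zero,
\begin{equation}\label{eq:lower}
 \Psi(0,c)\ge-C_0\lambda^5,\qquad0\le c\le2\lambda^3.
\end{equation}

\emph{Step 2: Raising a matrix variance of order $\lambda^2$.}
From now on, all low paths have total field $\lambda^3$. Let $P$ have a single window on $[4\lambda,5\lambda]$, so small that $\Psi(P)\le2\lambda^5$. Lemma~\ref{lem:limit} gives $\rho_y\le C_0\lambda^2$ for $y\le4\lambda$. By (R4), every low path $Q$ that is constant on $[4\lambda,\beta]$ satisfies
\begin{equation}\label{eq:first-rise}
 \Psi(Q)\le C_0\lambda^5+C_0\lambda^3t_Q^+(s).
\end{equation}

\emph{Step 3: Raising the remaining matrix variance.}
Let $C_1$ be a large constant depending only on $\beta_0$. Put $d_j=2^jC_1\lambda^2$ and $y_j=3\lambda-j\lambda/\log^2N$, and let $n$ be the index with $1/8<d_n\le1/4$. For $1\le j\le n$, define $P_j$ as follows. It has a window of size $1/4$ on $[y_j,y_{j-1}]$, a jump of $t$ by $d_j$ at level $y_{j-1}$, and a final window of size $1/4$ on $[3\lambda,4\lambda]$. Equation \eqref{eq:first-rise} gives $\Psi(P_1)\le C_0\lambda^5$. Applying (R4) at $P_j$ with $Q=P_{j+1}$ gives
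\begin{equation}\label{eq:chain}
 \Psi(P_{j+1})\le\Psi(P_j)+\lambda d_j\rho_{y_j}+C\lambda^5/\log^2N.
\end{equation}
In the system associated with $P_j$, Lemma~\ref{lem:limit} gives $\chi^2\le1+C_0\lambda^2$ and $\rho_{3\lambda}\le C_0\lambda^2$. Choose $y$ by Lemma~\ref{lem:admissible}(a) in the upper half of the first window. If $C_1$ is large, then $1-t(y)\chi^2\ge d_j/2$. Proposition~\ref{prop:state} therefore gives
\[
 q_y\le C_0\lambda^3/d_j\quad\text{if }d_j\le\lambda/2,\qquad
 q_y\le N^{\varepsilon/10}\lambda^3/d_j\quad\text{for all }j.
\]
Lemma~\ref{lem:window}, with $\ell=\lambda N^{-\varepsilon}$, gives $\rho_{y_j}\le2q_y^2+CN^{-2\varepsilon}\lambda q_y$. Summing \eqref{eq:chain} over the $O(\log N)$ values of $j$, we obtain $\Psi(P_n)\le C_0\lambda^5$.

The path $P_n$ has at least one eighth of both variances above level $\lambda$. Monotonicity and concavity give
\[
 \Psi(P_n)\ge\tfrac18\Psi(\lambda,\lambda^3)+\tfrac78\Psi(0,\lambda^3).
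\]
By \eqref{eq:lower}, $\Psi(\lambda,\lambda^3)\le C_0\lambda^5$. We also have $\Psi(\lambda,2\lambda^3)\ge-C_0\lambda^5$. Concavity in $c$ then gives $\Psi(\lambda,c)\le C_0\lambda^5$ for all $c\le\lambda^3$. Together with \eqref{eq:lower} and monotonicity in the level, this proves the proposition.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:moments}]
It suffices to consider small $\varepsilon$. Fix $A$ larger than twice the constants in \eqref{eq:base} and Proposition~\ref{prop:improve}. We claim that, for all large $N$ and all $\beta$,
\begin{equation}\label{eq:all-scales}
 \fM(x)\le Ax^5,\qquad N^{-1/6+\varepsilon/2}\le x\le1/C_0.
\end{equation}
By \eqref{eq:base}, the inequality is strict for $x\ge N^{-1/10}$. Suppose that the claim fails along a sequence. Since $\fM$ is continuous, there is a largest $\lambda$ in this range with $\fM(\lambda)=A\lambda^5$. Then \eqref{eq:hypothesis} holds with $\varepsilon/2$ in place of $\varepsilon$, which contradicts Proposition~\ref{prop:improve}.

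Now let $\lambda\ge N^{-1/6+\varepsilon}$ be small. Equation \eqref{eq:all-scales} gives $\Psi(\lambda,0)\le A\lambda^5$. For the lower bound, put $y=\lambda/2$ and $x=y/(14^3A^2)$. Taking $s=y$, $c=x^3$, and $\vartheta=14Ax^2$ in \eqref{eq:plant-b} gives $\Psi(y,x^3)\ge Ax^5$. By \eqref{eq:plant-a}, $\Psi(\lambda,0)\ge Ax^5/2$. In view of \eqref{eq:Psi-moment}, this proves \eqref{eq:moments} for $\beta\le N$. For $N<\beta\le\infty$, the logarithmic moment differs from its value at $\beta=N$ by at most $2\lambda$.

For the tails, put $Y=X_{N,\beta}-\E X_{N,\beta}$, and use \eqref{eq:moments} with $\varepsilon/6$ in place of $\varepsilon$. Chernoff's inequality, with $\lambda$ a small multiple of $x^{1/5}N^{-1/6}$, gives the upper bound in \eqref{eq:tails}. The Paley--Zygmund inequality for $e^{\lambda Y}$ gives
\[
 \Prob\{Y\ge cN\lambda^5/2\}\ge\tfrac14e^{-64CN\lambda^6}.
\]
Taking $\lambda$ to be a large multiple of $x^{1/5}N^{-1/6}$ gives the lower bound.
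\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
We may again assume that $\beta\le N$. Let $V=\Var X_{N,\beta}$ and $\lambda=N^{-1/6+\varepsilon/5}$. Convexity in the level and \eqref{eq:moments} give $\lambda^2V/2\le CN\lambda^6$. Hence $V\le CN^{1/3+4\varepsilon/5}$.

By \cite[Proposition~5.1]{AL}, the centered logarithmic moment at $\lambda$ is at most one whenever $\lambda^2(V+\beta^{-2})\le(\log3)^2/64$. The lower bound in \eqref{eq:moments} tends to infinity, so this condition fails for large $N$. Thus $V\ge cN^{1/3-2\varepsilon/5}$.

Chebyshev's inequality gives the upper bound on the typical deviation. For the lower bound, let $E_1$ be an independent exponential variable of mean one. The proof of \cite[Proposition~5.1]{AL} shows that $X_{N,\beta}+E_1/\beta$ has a log-concave density. Such a density is bounded by the reciprocal of its standard deviation. Therefore
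\[
 \Prob\{|X_{N,\beta}-\E X_{N,\beta}|\le u\}\le C_0(u+1)V^{-1/2}.
\]
Taking $u=N^{1/6-\varepsilon}$ completes the proof.
\end{proof}

\providecommand{\g}{\gamma}
\end{document}
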